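# Azumaya algebras on smooth varieties and the resolution property for stacks with finite inertia

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\operatorname{Br}(X)=\operatorname{Br}'(X)$ for every algebraic space with the resolution property. This answers Grothendieck's question on Azumaya algebras for all smooth separated varieties, with no quasi-projectivity assumption. More generally, an algebraic stack with finite inertia has the resolution property whenever its coarse moduli space does. In particular, every separated Deligne–Mumford stack of finite type over a field with quasi-projective coarse space is a global quotient, with no smoothness or tameness assumption.

## 1. Introduction

Aldrovandi [Ald] represents Deligne cohomology classes of a smooth separated complex variety by gerbes and 2-gerbes bound by complexes. The basic realization problem in this subject is whether a gerbe of finite order comes from a finite-dimensional object, namely a projective bundle. This is Grothendieck's question [Gro]: is the inclusion
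$$\operatorname{Br}(X)\subset \operatorname{Br}'(X):=H^2_{\text{ét}}(X,\mathbf G_m)_{\rm tors}$$
an equality? By Edidin, Hassett, Kresch and Vistoli [EHKV], it is a special case of the question of which stacks are global quotients.

A quasi-compact, quasi-separated algebraic space, or a Noetherian algebraic stack, has the *resolution property* if every quasi-coherent sheaf of finite type is a quotient of a vector bundle. When the stabilizers are affine, this is equivalent to being of the form $[Y/\mathrm{GL}_n]$ with $Y$ quasi-affine (Totaro [Tot], Gross [Grs]). It holds for schemes with an ample family of line bundles. These include the regular, and the $\mathbf Q$-factorial, separated Noetherian schemes and all their subschemes [Tot, §2].

### Previous results

Gabber proved $\operatorname{Br}=\operatorname{Br}'$ for affine schemes and separated unions of two affines [Gab], and later for schemes with an ample line bundle (see de Jong [dJ]). Separated surfaces were settled by Grothendieck, Schröer [Sch] and Mathur [Ma2]. Mathur also treated certain pushouts and contractions, and showed under mild hypotheses that every class is represented outside codimension 3. The question remained open even for smooth separated complex threefolds; see the introduction of [Ma1]. There is a non-separated counterexample [EHKV].

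For separated stacks of finite type over a field, a quotient presentation was known in these general cases:

- smooth Deligne–Mumford stacks with trivial generic stabilizer [EHKV], with the resolution property if the coarse space is a scheme [Tot];
- smooth, generically tame Deligne–Mumford stacks with quasi-projective coarse space (Kresch–Vistoli [KV], using Gabber's theorem);
- tame curves, normal tame surfaces, and tame gerbes over quasi-projective schemes [Ma1].

The survey [Sur] lists as open whether every separated Deligne–Mumford stack is a global quotient.

### New results

**Theorem A.** *If $X$ is a quasi-compact, quasi-separated algebraic space with the resolution property, then $\operatorname{Br}(X)=\operatorname{Br}'(X)$. In particular, $\operatorname{Br}(X)=H^2_{\text{ét}}(X,\mathbf G_m)$ for every regular separated Noetherian scheme.*

**Theorem B.** *Let $\mathcal X$ be a quasi-separated algebraic stack of finite type over a Noetherian scheme, with finite inertia. If its coarse moduli space has the resolution property, then so does $\mathcal X$. Hence $\mathcal X\cong[Y/\mathrm{GL}_n]$ with $Y$ quasi-affine.*

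Section 7 gives consequences for Deligne–Mumford stacks and for the gerbes of [Ald]. We do not prove that every separated algebraic space has the resolution property. Our theorems reduce the separated cases of both questions above to that one.

### Method

We construct a bundle whose fibres are multiples of the regular representations of the stabilizers, as Pardon [Par] did for topological orbispaces. As in [Gab] and [Ma1], we glue after adjusting classes in $K$-theory. The problem becomes that of extending a bundle from a punctured local spectrum to a given open subset of the coarse space.

There are two new constructions. Symmetric powers show that extendability passes to cokernels up to an error of arbitrarily small relative rank (Proposition 4.1). This replaces the generic maps of [dJ], which require an ample line bundle. Exterior algebras show that extendability passes to self-extensions with no error (Proposition 4.3). Cofinality arguments in the spirit of [TT] then remove the error.

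Throughout, $E^n$ denotes a direct sum of $n$ copies of $E$, and "Noetherian" includes quasi-compact and quasi-separated.

## 2. Regular bundles

Let $\pi:\mathcal X\to X$ be a finite type morphism from a Noetherian algebraic stack to a Noetherian algebraic space. Let $T$ be a Noetherian algebraic space flat over $X$. A *bundle over $T$* is a vector bundle of constant rank on $\mathcal X_T=\mathcal X\times_XT$. We omit pullbacks from the notation in tensor products.

A *chart over $T$* is a finite locally free morphism $p:Y\to\mathcal X_T$ of constant positive degree such that $Y\to T$ is finite. We assume:

$(*)$ Charts exist étale locally on $X$.

Then $\pi$ is universally closed. For a chart of degree $d$, put $P=p_*\mathcal O_Y$. Suppose $T$ is a scheme and $G$ is a bundle of rank $g$ over $T$. Projective modules of constant rank over semilocal rings are free, so
$$G\otimes P\cong p_*p^*G\cong P^g\quad\text{Zariski locally on }T.\tag{1}$$
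For a second chart, of degree $d'$, this gives $P'^{\,d}\cong P\otimes P'\cong P^{d'}$ locally. Thus the following definition does not depend on the charts.

**Definition.** A bundle $E$ over $T$ is *regular* if, étale locally on $T$, we have $E^a\cong P^b$ for some $a\ge1$ and $b\ge0$.

**Theorem 2.1.** *If $(*)$ holds and $X$ has the resolution property, there is a regular bundle of positive rank over $X$.*

The proof occupies Sections 2–6.

**Lemma 2.2.** *Let $E,E'$ be regular bundles over $T$.*

*(a) The bundles $E\oplus E'$, $E^\vee$, and $E\otimes G$ for any bundle $G$, are regular.*

*(b) For quasi-coherent $\mathcal F$ on $\mathcal X_T$ and $i>0$, we have $R^i\pi_*(E\otimes\mathcal F)=0$. The sheaf $\pi_*(E\otimes\mathcal F)$ is coherent if $\mathcal F$ is. For quasi-coherent $M$ on $T$, we have $\pi_*(E\otimes M)=\pi_*E\otimes M$.*

*(c) If two terms of a short exact sequence of bundles are regular, so is the third. The sequence then splits if $T$ is affine.*

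*(d) If $T$ is a scheme and $E,E'$ have the same rank, then Zariski locally $E^n\cong E'^{\,n}$ for some $n\ge1$.*

We write $\mathcal Hom(E,E')=\pi_*(E^\vee\otimes E')$. By (a) and (b), it is a coherent sheaf on $T$, and
$$\operatorname{Ext}^i(E,E')=H^i(T,\mathcal Hom(E,E')).$$
Its formation commutes with flat base change.

*Proof.* (a) Sums and tensor products follow from (1). Locally $P^\vee\otimes P\cong P^d$, and the left side is self-dual. Hence $(P^\vee)^d\cong P^d$ locally.

(b) The assertions are étale local and pass to direct summands, so we may take $E=P$. Then $R\pi_*(P\otimes\mathcal F)=R(\pi p)_*p^*\mathcal F$, and $\pi p$ is finite.

(c) In $0\to G\to H\to B\to0$, at least one end is regular, so $B^\vee\otimes G$ is regular. By (b), the sequence splits over affines. This settles the case where both ends are regular.

Suppose $G$ and $H$ are regular; the remaining case is symmetric. Over a strict henselization $R$ of $T$ we have $P^h\cong P^g\oplus B^a$ for suitable $g,h$ and $a\ge1$. The algebra $\operatorname{End}(P^h)$ is finite over the henselian local ring $R$, so the Krull–Schmidt theorem applies. It gives $B^a\cong P^{h-g}$. This isomorphism spreads to an étale neighbourhood.

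(d) Let $(R,\mathfrak m)$ be the local ring at $t\in T$. For some $a\ge1$, we have $E^a\cong E'^{\,a}$ over a finite étale extension of the henselization $R^h$. Pushing forward gives an isomorphism $E^n\cong E'^{\,n}$ over $R^h$. Modulo $\mathfrak m$, it agrees with some $\varphi\in\mathcal Hom(E^n,E'^{\,n})_t$. Thus $\varphi$ is invertible at every point of $\mathcal X_T$ above $t$. Since $\pi$ is closed, $\varphi$ is invertible over a neighbourhood of $t$. ∎

## 3. The extension problem

Assume the hypotheses of Theorem 2.1. We may assume $X$ connected, because ranks on different components can be matched by taking multiples. The resolution property implies that $X$ has affine diagonal [Tot, Proposition 1.3]. So a morphism from an affine scheme to $X$ is affine, and fibre products of affine schemes over $X$ are affine.

Choose an open $V\subset X$, possibly empty, that is maximal among those over which there is a regular bundle $\tilde F$ of positive rank. Suppose $V\ne X$. Let $Z$ be the reduced complement, and let $z$ be the generic point of a component of $Z$.

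There is an affine étale neighbourhood $(U_1,u)\to(X,z)$ such that:

- there is a chart over $U_1$, with associated bundle $P$ of rank $d$;
- $U_1\times_XZ\to Z$ is an open immersion.

Indeed, by $(*)$ there is a chart over a finite étale extension of the henselian local ring at $z$. By composition, it is also a chart over the henselian local ring itself. Spread it out to an étale neighbourhood with trivial residue field extension at $z$. Since $z$ is generic in $Z$, shrinking gives the second property. (For these local rings, see [St, Decent Algebraic Spaces].)

Put
$$U=\operatorname{Spec}\mathcal O_{U_1,u},\qquad W=U\times_XV=U\smallsetminus\{u\}.$$
The diagonal of $U_1\times_XU_1$ is open and closed, and its complement lies over $V$. Localizing gives
$$U\times_XU=U\sqcup U'',\qquad W\times_XU=W\sqcup U'',\tag{2}$$
where $U''$ is affine and lies over $V$.

It suffices to prove the following.

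**Proposition 3.1.** *There are $n\ge1$ and a regular bundle $\tilde E$ of rank $nd$ over $V$ with $\tilde E|_W\cong P^n|_W$.*

To see that this suffices, shrink $U_1$ so that the isomorphism extends to $U_1\times_XV$. Then $\tilde E$ and $P^n$ glue by étale descent. The descent datum on $U_1\times_XU_1$ is the identity on the diagonal, and is supplied by $\tilde E$ on the complement. We obtain a regular bundle of positive rank over the union of $V$ and the image of $U_1$. This contradicts maximality.

If $W$ is empty, Proposition 3.1 only requires matching ranks. From now on $W\neq\emptyset$.

**Definition.** Let $\mathcal C$ be the class of bundles $G$ over $W$ such that, for some $n\ge1$, the bundle $G^n$ is isomorphic to the restriction of a regular bundle over $V$.

Members of $\mathcal C$ are regular. The class is closed under direct sums and tensor products, and contains $F=\tilde F|_W$. If $G^n\in\mathcal C$ with $n\ge1$, then $G\in\mathcal C$. We must show that $P|_W\in\mathcal C$.

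Besides the affine diagonal, the resolution property enters only through this standard form of Lazard's theorem.

**Lemma 3.2.** *Let $\rho:T\to X$ be flat with $T$ affine, and put $\mathcal M=\rho_*\mathcal O_T$. The category of maps $N\to\mathcal M$, with $N$ a vector bundle on $X$, is filtered and has colimit $\mathcal M$.*

*Proof.* The category has finite direct sums. Suppose a composite $N_1\xrightarrow{h}N_0\to\mathcal M$ is zero. The second map is a section of $\rho^*N_0^\vee$. By flatness, this section lies in $\rho^*K$, where $K=\ker h^\vee$. Choose a surjection $M\to K$ from a vector bundle. Since $T$ is affine, the section lifts to $\rho^*M$. Hence $N_0\to\mathcal M$ factors through $N_0\to M^\vee$, which kills $h$.

This proves that the category is filtered. Every quasi-coherent sheaf on $X$ is a union of images of vector bundles. Applied to $\mathcal M$, this shows that the colimit surjects onto $\mathcal M$. Applied to the kernels of the maps $N_0\to\mathcal M$, together with the preceding paragraph, it gives injectivity. ∎

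Restriction to the diagonal of $T\times_XT$ defines $\lambda:\mathcal M|_T\to\mathcal O_T$ with $\lambda(1)=1$. We also write $\lambda$ for the induced functional on $N|_T$. We may restrict attention to those $N$ having a global section $s$ that maps to $1$. For these,
$$N|_T=\mathcal O_T\,s\oplus\ker\lambda.\tag{3}$$

## 4. Two closure properties

### Cokernels

**Proposition 4.1.** *Let $0\to G\xrightarrow{\iota}H\to B\to0$ be an exact sequence of bundles over $W$, with $G,H\in\mathcal C$. Then $B^m\oplus H\in\mathcal C$ for every $m\ge1$.*

*Proof.* We may replace the sequence by a multiple. So assume that $G,H$ are restrictions of regular bundles $\tilde G,\tilde H$ over $V$. We have $\operatorname{rk}\tilde G\le\operatorname{rk}\tilde H$. After taking a further multiple, the definition of regularity gives an étale surjection $V'\to V$, with $V'$ affine, and a split injection $\varphi:\tilde G|_{V'}\to\tilde H|_{V'}$.

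Apply Lemma 3.2 to $T=U\sqcup V'$. Since $V\times_XT=W\sqcup V'$, the pair $(\iota,\varphi)$ defines a map over $V$,
$$\Phi:\tilde G\to\tilde H\otimes\mathcal M,\qquad(1\otimes\lambda)\Phi|_{V'}=\varphi.$$

Its restriction to $W$ amounts to a map from $G$ to $H$ over
$$W\times_XT=W\sqcup T'',\qquad T''=U''\sqcup(U\times_XV').$$
On the diagonal component $W$, this map is $\iota$. The scheme $T''$ is affine, so the pullback of $\iota$ along the first projection $T''\to W$ is split. Thus the map factors through $\iota$ on both components. We obtain $\Psi:H\to H\otimes\mathcal M$ over $W$ with
$$\Phi|_W=\Psi\iota,\qquad(1\otimes\lambda)\Psi=\mathrm{id}_H.$$

Sections over $V$ and $W$ commute with filtered colimits. So we may replace $\mathcal M$ by a vector bundle $N$ satisfying (3), keeping all the displayed identities. Let $k+1$ be its rank. For $n\ge1$, multiplication in the symmetric algebra gives
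$$\Phi_n:\tilde G\otimes\operatorname{Sym}^{n-1}N\to\tilde H\otimes\operatorname{Sym}^nN,$$
and likewise $\Psi_n$ over $W$.

*The map $\Phi_n$ is injective on every fibre.* It suffices to check this at field-valued points of $\mathcal X_{V'}$. There, choose a basis $e_0=s,e_1,\dots,e_k$ of $N$ with $e_i\in\ker\lambda$ for $i>0$. Then $\Phi=\varphi e_0+\sum_{i>0}\varphi_ie_i$. If a nonzero polynomial with coefficients in $\tilde G$ has leading term $g\,e_0^j$ with respect to $e_0$, its image has leading term $\varphi(g)e_0^{j+1}\ne0$.

Thus $\operatorname{coker}\Phi_n$ is a bundle over $V$. It is regular by Lemma 2.2.

*We compute its restriction to $W$.* Since $U$ is local, there is a basis of the same kind for $N|_U$. In it, $\Psi=e_0+\sum_{i>0}\psi_ie_i$ with $\psi_i\in\operatorname{End}(H)$. This is monic in $e_0$. Division with remainder shows that $\Psi_n$ is injective and that
$$H\otimes\operatorname{Sym}^nN=\operatorname{im}\Psi_n\ \oplus\ \bigl(H\otimes\operatorname{Sym}^n\langle e_1,\dots,e_k\rangle\bigr).$$
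Since $\Phi_n|_W=\Psi_n(\iota\otimes1)$, we get
$$(\operatorname{coker}\Phi_n)|_W\cong B^t\oplus H^r,\qquad t=\binom{n+k-1}{k},\quad r=\frac kn\,t.$$

Choose $n\ge mk$, so that $t\ge mr$. Then
$$(B^m\oplus H)^t\cong(B^t\oplus H^r)^m\oplus H^{t-mr}\in\mathcal C.\qquad∎$$

### Self-extensions

Let $\mathcal N$ be the direct image of $\mathcal O_U$ on $X$.

**Lemma 4.2.** *We have $\Lambda^j\mathcal N=0$ for $j\gg0$. For every quasi-coherent sheaf $\mathcal H$ on $V$:*

*(a) the restriction $H^1(V,\mathcal H\otimes\mathcal N)\to H^1(W,\mathcal H\otimes\mathcal N)$ is bijective;*

*(b) $H^i(V,\mathcal H\otimes\Lambda^j\mathcal N)=H^i(W,\mathcal H\otimes\Lambda^j\mathcal N)=0$ for $i>0$ and $j\ge2$.*

*Proof.* By (2), the map in (a) is $H^1(W,\mathcal H)\to H^1(W\sqcup U'',\mathcal H)$. It is the identity on the first component, and $U''$ is affine. This proves (a).

The $j$-fold fibre product of $U$ over $X$ is affine, and its partial diagonals are open and closed. Let $C_j$ be the complement of their union. It is affine, and $S_j$ acts freely on it. It lies over $V$ for $j\ge2$. It is empty for $j\gg0$, because the geometric fibres of $U_1\to X$ have bounded cardinality. The quotient $\bar C_j=C_j/S_j$ is affine; let $q:\bar C_j\to X$ be the induced map.

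For a flat module $M$ over any ring,
$$\Lambda^jM=M^{\otimes j}\Big/\sum_\tau(M^{\otimes j})^\tau,$$
where $\tau$ runs through the transpositions. This is immediate for free modules, and follows in general by taking filtered colimits.

Apply this étale locally to $\mathcal N$. Functions supported on a partial diagonal are fixed by the corresponding transposition, so they vanish in the quotient. On $C_j$ each $\tau$ acts freely, so its invariants are the image of $1+\tau$. Hence $\Lambda^j\mathcal N=q_*\mathcal L$, where $\mathcal L$ is the quasi-coherent sheaf on $\bar C_j$ attached to
$$\mathcal O(C_j)\Big/\sum_\tau(1+\tau)\mathcal O(C_j).$$

This gives the vanishing for large $j$. It also gives (b): the map $q$ is affine, and for $j\ge2$ the schemes $\bar C_j\times_XV=\bar C_j$ and $\bar C_j\times_XW=\bar C_j\times_XU$ are affine. ∎

**Proposition 4.3.** *If $A\in\mathcal C$ and $0\to A\to E\to A\to0$ is exact, then $E\in\mathcal C$.*

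*Proof.* After taking a multiple, $A$ is the restriction of a regular bundle $\tilde A$ over $V$. Put $\mathcal H=\mathcal Hom(\tilde A,\tilde A)$. If $M$ is $\mathcal N$ or a vector bundle on $X$, then $\mathcal H\otimes\Lambda^{>0}M$ is a nilpotent ideal of the algebra $\mathcal H\otimes\Lambda M$. So
$$\mathcal G(M)=1+\mathcal H\otimes\Lambda^{>0}M$$
is a sheaf of groups on the étale site of $V$, and likewise of $W$. In particular, $\mathcal G(\mathcal O)\cong\mathcal H$. The given extension is a class $\xi\in H^1(W,\mathcal G(\mathcal O))$.

Filtering by exterior degree exhibits $\mathcal G(\mathcal N)$ as a finite iterated central extension of $\mathcal H\otimes\mathcal N$ by the sheaves $\mathcal H\otimes\Lambda^j\mathcal N$, $j\ge2$. A central extension whose kernel has vanishing $H^1$ and $H^2$ induces a bijection on $H^1$ [Gir]. So Lemma 4.2(b) gives
$$H^1(T,\mathcal G(\mathcal N))\cong H^1(T,\mathcal H\otimes\mathcal N)\qquad(T=V,W).$$
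By Lemma 4.2(a), the restriction $H^1(V,\mathcal G(\mathcal N))\to H^1(W,\mathcal G(\mathcal N))$ is therefore bijective. In particular, the image of $\xi$ under $1:\mathcal O\to\mathcal N$ extends to $V$.

By Lemma 3.2, $\mathcal G(\mathcal N)$ is the filtered colimit of the $\mathcal G(N)$. On a Noetherian algebraic space, nonabelian $H^1$ commutes with filtered colimits, since it is computed using finite étale covers. Hence there are a vector bundle $N\to\mathcal N$, a section $s:\mathcal O\to N$ lifting $1$, and a class
$$\eta\in H^1(V,\mathcal G(N))\quad\text{with}\quad\eta|_W=s_*\xi.$$

The group $\mathcal G(N)$ acts on $\tilde A\otimes\Lambda N$ by left multiplication. Twisting this bundle by $\eta$ gives a regular bundle $\tilde E$ over $V$.

By (3), $N|_U=\mathcal Os\oplus N'$, with $N'$ free of some rank $k$. So $\Lambda N|_U=\Lambda(\mathcal Os)\otimes\Lambda N'$. If $(\xi_{ab})$ is an additive cocycle for $\xi$, then $s_*\xi$ has cocycle $1+\xi_{ab}\otimes s$. This acts trivially on the factor $\Lambda N'$, and twists $A\otimes\Lambda(\mathcal Os)=A\oplus As$ into $E$. Therefore
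$$\tilde E|_W\cong E\otimes\Lambda N'\cong E^{2^k}.\qquad∎$$

## 5. Exact complexes over $W$

**Lemma 5.1.** *Let $E,G$ be regular bundles over $W$, with $E$ of positive rank. There is a bounded exact complex, whose terms are finite sums of copies of $E$, such that $G$ is a direct summand of one of its cycle bundles.*

The cycles of such a complex are regular, by Lemma 2.2(c) and induction from the right.

*Proof.* Work in the derived category $\mathbf D=D_{\rm qc}(\mathcal X_W)$. Let $f_1,\dots,f_c$ generate the maximal ideal of $U$. The affine schemes $W_{f_i}$ cover $W$. By Lemma 2.2(b), we have:

(i) For regular bundles $G',G''$, the group $\operatorname{Ext}^j(G',G'')$ vanishes for $j\ge c$. For $j>0$, each of its elements is killed by all $f_i^\nu$ when $\nu\gg0$.

Let $K_\nu=[\mathcal O^c\to\Lambda^2\mathcal O^c\to\dots\to\Lambda^c\mathcal O^c]$ be the truncated Koszul complex of $(f_1^\nu,\dots,f_c^\nu)$, placed in degrees $0,\dots,c-1$. The map $\mathcal O\to K_\nu$ is a quasi-isomorphism on $W$. The colimit of the $K_\nu$ is the Čech complex of our affine cover. Using Lemma 2.2(b) again, we get:

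(ii) If $L,M$ are bounded complexes of regular bundles, every morphism $L\to M$ in $\mathbf D$ is represented by a chain map $L\to M\otimes K_\nu$ for some $\nu$.

Call a bounded complex of finite sums of $E$ an *$E$-complex*. Let $\mathcal T$ be the class of regular bundles isomorphic in $\mathbf D$ to an $E$-complex. It is closed under sums. By (ii) and mapping cones, it is also closed under cokernels of subbundle inclusions.

*Step 1: $G$ is a summand of a member of $\mathcal T$.*

By Lemma 2.2(d), a regular bundle is a quotient of a sum of copies of $E$ over each member of a finite cover of $W$ by principal opens. Clearing denominators shows that it is such a quotient over $W$. The kernel is regular. Thus $G$ has a possibly infinite resolution by finite sums of $E$.

Let $L$ be the part of this resolution in degrees $[1-c,0]$. There is a triangle $L\to G\to G'[c]$ with $G'$ regular. Its last map vanishes by (i). So $G$ is a retract of $L$ in $\mathbf D$.

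Suppose now that $G$ is a retract of a complex $L$ in degrees $[-m,0]$ with terms in $\mathcal T$, where $m\ge1$. Consider the chain map
$$g=(f_1^\nu,\dots,f_c^\nu):L\to(L^{-m})^c[m].$$
By (i), its composite with $G\to L$ vanishes for large $\nu$. So $G\to L$ lifts to $L'=\operatorname{cone}(g)[-1]$, and $G$ is a retract of $L'$.

The first differential of $L'$ is a map
$$L^{-m}\to L^{-m+1}\oplus(L^{-m})^c.$$
It is a subbundle inclusion, because the $f_i$ have no common zero on $W$. Its cokernel lies in $\mathcal T$. So $L'$ is quasi-isomorphic to a complex in degrees $[-m+1,0]$ with terms in $\mathcal T$. Descending to $m=0$ proves Step 1.

*Step 2: every $J\in\mathcal T$ is isomorphic in $\mathbf D$ to an $E$-complex in degrees $\ge0$.*

Suppose $J\cong L$, an $E$-complex in degrees $\ge-m$, with $m\ge1$. The projection $L\to L^{-m}[m]$ is a class $\theta\in\operatorname{Ext}^m(J,L^{-m})$. Choose $\nu$ with $f_i^\nu\theta=0$ for all $i$, and put $M=L\otimes K_\nu$.

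Under $J\cong M$, the projection $M\to M^{-m}[m]$ is the class $(f_i^\nu\theta)_i=0$. Hence the subcomplex $M'$ formed by the terms of degree $>-m$ satisfies
$$M'\cong J\oplus M^{-m}[m-1]\quad\text{in }\mathbf D.$$
By (ii), the projection to the second summand is represented by a chain map
$$h:M'\to M^{-m}\otimes K_{\nu'}[m-1].$$
Then $\operatorname{cone}(h)[-1]$ is an $E$-complex in degrees $\ge-m+1$, and it is isomorphic to $J$. Induction proves Step 2.

*Step 3.* Choose $J\in\mathcal T$ having $G$ as a summand. Step 2 gives a finite right resolution of $J$ by sums of $E$. Apply Step 2 to $J^\vee$ and $E^\vee$, and dualize, to get a finite left resolution. Splice the two resolutions. ∎

## 6. Proof of Proposition 3.1

All bundles in this section are regular bundles over $W$. We write $P$ for $P|_W$.

**Step 1. Every regular bundle is a summand of a member of $\mathcal C$.**

By Lemma 5.1, it suffices to treat the cycles $J_i$ of a bounded exact complex $M$ of sums of $F$. They vanish for $i\ll0$. Suppose $J_i\oplus J'\in\mathcal C$. The inclusion $J_i\subset M^i$ and the identity of $J'$ give an exact sequence
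$$0\to J_i\oplus J'\to M^i\oplus J_i\oplus J'\to J_{i+1}\oplus J_i\to0.$$
Its first two terms are in $\mathcal C$. By Proposition 4.1, $J_{i+1}$ is a summand of a member of $\mathcal C$.

**Step 2. A multiple of $[P]$ is a difference of classes from $\mathcal C$.**

Let $K_0$ be the Grothendieck group of the exact category of regular bundles over $W$. Tensor product makes it a commutative ring, possibly without unit.

If $E,E'$ have the same rank, then $[E]-[E']$ is nilpotent in $K_0\otimes\mathbf Q$. Indeed, by Lemma 2.2(d) and clearing denominators, there are maps $\varphi_1,\dots,\varphi_l:E^n\to E'^{\,n}$, with $n\ge1$, such that at each point at least one is invertible. The tensor product of these two-term complexes is exact. Hence $(n[E']-n[E])^l=0$.

Put $x=[F]/\operatorname{rk}F$ and $y=[P]/d$. Then $x^2-x$ and $x-y$ are nilpotent. Also $y^2=y$, because (1) gives $P\otimes P\cong P^d$ over the local scheme $U$.

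Choose $l\ge1$ with $(x^2-x)^l=0$. Choose $g\in\mathbf Q[t]$ with $g\equiv0\pmod{t^l}$ and $g\equiv1\pmod{(t-1)^l}$. Then $e=g(x)$ is idempotent and $e-x$ is nilpotent. So $e-y$ is nilpotent. Since $e$ and $y$ are idempotents, $(e-y)^3=e-y$, and therefore $y=e$.

The polynomial $g$ has no constant term, and $F^{\otimes j}\in\mathcal C$ for $j\ge1$. Clearing denominators and torsion in $y=g(x)$ gives
$$[P^a\oplus F_2]=[F_1]\quad\text{in }K_0,\qquad a\ge1,\quad F_1,F_2\in\mathcal C.\tag{4}$$

**Step 3. There is $Q\in\mathcal C$ with $P^a\oplus Q\in\mathcal C$.**

Write (4) in terms of the defining relations of $K_0$, and add up the relations occurring with each sign. This gives exact sequences $0\to A_i\to E_i\to B_i\to0$, for $i=1,2$, and an isomorphism
$$F_1\oplus E_1\oplus A_2\oplus B_2\cong P^a\oplus F_2\oplus A_1\oplus B_1\oplus E_2.\tag{5}$$
Adding a split sequence to either exact sequence preserves (5). So by Step 1 we may assume $A_i,B_i\in\mathcal C$.

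Put $D_i=A_i\oplus B_i$. Adding the split sequence $0\to B_i\to D_i\to A_i\to0$ to the $i$th sequence shows that $E_i\oplus D_i$ is an extension of $D_i$ by itself. So $E_i\oplus D_i\in\mathcal C$ by Proposition 4.3.

Add $D_1\oplus D_2$ to both sides of (5):
$$F_1\oplus(E_1\oplus D_1)\oplus D_2^2\ \cong\ P^a\oplus\bigl(F_2\oplus D_1^2\oplus(E_2\oplus D_2)\bigr).$$
The left side is in $\mathcal C$, and so is the bracket on the right. Let $Q$ be that bracket.

**Step 4. A bundle $A$ with a self-extension that is a sum of copies of $P$.**

By Lemma 5.1, there is a bounded exact complex $M$ of sums of $P^a$, with cycles $J_i$, such that $Q$ is a summand of some $J_i$. Set
$$A=P^a\oplus\bigoplus_iJ_i.$$
Sum the sequences $0\to J_i\to M^i\to J_{i+1}\to0$ and the split self-extension of $P^a$. This gives an exact sequence
$$0\to A\to P^b\to A\to0,\qquad b\ge1.\tag{6}$$
By Proposition 4.3, it remains only to show that $A\in\mathcal C$.

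**Step 5. There is $C\in\mathcal C$, a summand of a power of $A$, with $A\oplus C\in\mathcal C$.**

Let $\mathcal C_A$ consist of the members of $\mathcal C$ that are summands of some $A^n$. Call $G$ *good* if $G\oplus C\in\mathcal C_A$ for some $C\in\mathcal C_A$. Sums of good bundles are good. Both $Q$ and $P^a\oplus Q$ lie in $\mathcal C_A$. So $P^a$ is good, and hence every $M^i$ is good.

Suppose $J_i$ is good. Choose one $C\in\mathcal C_A$ such that $J_i\oplus C$ and $M^i\oplus C$ both lie in $\mathcal C_A$. Apply Proposition 4.1, with $m=1$, to
$$0\to J_i\oplus C\to M^i\oplus C\to J_{i+1}\to0.$$
It gives $J_{i+1}\oplus(M^i\oplus C)\in\mathcal C$. This bundle is a summand of a power of $A$, so $J_{i+1}$ is good. By induction all $J_i$ are good. Hence $A$ is good, as required.

**Step 6. Cancellation.**

With $C$ as in Step 5, write $A^n\cong C\oplus C'$ with $n\ge1$. Then
$$H=(A\oplus C)^n\cong C^{n+1}\oplus C'$$
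lies in $\mathcal C$. Apply Proposition 4.1, with $m=n$, to the split sequence $0\to C^{n+1}\to H\to C'\to0$. It shows that $\mathcal C$ contains
$$C'^{\,n}\oplus H\cong(C\oplus C')^{n+1}\cong A^{n(n+1)}.$$
So $A\in\mathcal C$. By (6) and Proposition 4.3, $P\in\mathcal C$.

This proves Proposition 3.1, and with it Theorem 2.1. ∎

## 7. The main theorems and their consequences

**Proof of Theorem A.** Suppose first that $X$ is Noetherian. Let $\alpha\in H^2(X,\mathbf G_m)$ be killed by $n\ge1$. By the fppf Kummer sequence, $\alpha$ lifts to the class of a $\mu_n$-gerbe $\mathcal X\to X$. This gerbe is a smooth algebraic stack over $X$, so it has sections étale locally. A section is a $\mu_n$-torsor over the gerbe, hence a chart. Its bundle $P$ contains each character of $\mu_n$ once.

Theorem 2.1 gives a regular bundle $E$ of positive rank. Its weight-one summand $E_1$ has rank $(\operatorname{rk}E)/n>0$. The algebra $E_1^\vee\otimes E_1$ descends to an Azumaya algebra on $X$ whose class is $\alpha$, up to the usual sign convention (see [EHKV, Theorem 3.6] and [dJ]). Thus $\alpha\in\operatorname{Br}(X)$.

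In general, $X$ has a $\mathrm{GL}_r$-torsor with quasi-affine total space [Grs]. Write $X=\varprojlim X_i$, with $X_i$ of finite presentation over $\mathbf Z$ and affine transition maps. For large $i$, the torsor descends to $X_i$ and has quasi-affine total space [Ry2, Theorems C and D]. So $X_i$ has the resolution property. For large $i$, the class $\alpha$ also comes from a torsion class on $X_i$, and the Noetherian case applies.

Finally, a regular separated Noetherian scheme has the resolution property, and its group $H^2(X,\mathbf G_m)$ is torsion [Gro]. ∎

**Proof of Theorem B.** Let $\pi:\mathcal X\to X$ be the coarse space map. We use the Keel–Mori theorem with its local description ([KM], [Con], [Ry1, §6]). It says that $X$ is of finite type over the base and that $\pi$ is a proper universal homeomorphism. Moreover, $X$ has an étale cover by affine schemes $T$ such that $\mathcal X_T$ has a finite locally free cover by an affine scheme $Y$.

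The map $Y\to T$ is proper and affine, hence finite. After shrinking $T$, the cover has constant degree. So $(*)$ holds, and Theorem 2.1 gives a regular bundle $E$ of positive rank.

For coherent $\mathcal F$ on $\mathcal X$, we claim that the evaluation map
$$E\otimes\pi^*\pi_*(E^\vee\otimes\mathcal F)\to\mathcal F$$
is surjective. The claim is étale local on $X$ and is unchanged on replacing $E$ by a multiple. So we may assume that $X$ is affine with a chart, and that $E=P^\vee$.

Then $\operatorname{Hom}(E,-)=\Gamma(Y,p^*(-))$ is exact and faithful on quasi-coherent sheaves. If $\mathcal Q$ is the cokernel of evaluation, the map $\operatorname{Hom}(E,\mathcal F)\to\operatorname{Hom}(E,\mathcal Q)$ is both surjective and zero. Hence $\mathcal Q=0$, proving the claim.

The coherent sheaf $\pi_*(E^\vee\otimes\mathcal F)$ is a quotient of a vector bundle $N$ on $X$. So $\mathcal F$ is a quotient of $E\otimes\pi^*N$. The presentation $[Y/\mathrm{GL}_n]$ follows from [Tot] and [Grs]. ∎

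**Corollary 7.1.** *Let $\mathcal X$ be a separated Deligne–Mumford stack of finite type over a field, with coarse space $X$.*

*(a) If $X$ is quasi-projective, then $\mathcal X$ has the resolution property and admits a finite flat cover by a quasi-projective scheme.*

*(b) If $\mathcal X$ is smooth and $X$ is a scheme, then $\mathcal X$ has the resolution property.*

*Proof.* (a) Theorem B applies. By [KV, Theorem 2.1], a separated Deligne–Mumford quotient stack of finite type over a field, with quasi-projective coarse space, has such a cover.

(b) Étale locally, $X$ is the quotient of a smooth affine scheme by a finite group. So $X$ is normal and $\mathbf Q$-factorial. Being separated, it has an ample family of line bundles [Tot, §2]. Theorem B applies. ∎

We end with the gerbes of [Ald]. Let $X$ be a smooth separated complex variety and let $p\ge1$. On $X^{\rm an}$ consider the complex
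$$\mathcal D_p=\bigl[\mathcal O^\times\xrightarrow{d\log}\Omega^1\to\dots\to\Omega^{p-1}\bigr].$$
Its second hypercohomology is the analytic Deligne cohomology group $H^3_{\mathcal D}(X,\mathbf Z(p))$. For $p=1,2,3$ this group classifies, respectively, holomorphic gerbes, gerbes with connective structure, and gerbes with connective structure and curving [Ald, §§2–3].

The local liftings of a $\mathrm{PGL}_m$-torsor to $\mathrm{SL}_m$ form a $\mu_m$-gerbe. Through $\mu_m\to\mathcal D_p$, this defines a class in $H^3_{\mathcal D}(X,\mathbf Z(p))$.

**Corollary 7.2.** *Every torsion class in $H^3_{\mathcal D}(X,\mathbf Z(p))$ arises in this way from an algebraic $\mathrm{PGL}_m$-torsor on $X$, for some $m$.*

*Proof.* Multiplication by $n$ on $\mathcal D_p$ is surjective with kernel $\mu_n$. So a class killed by $n$ comes from some
$$\beta\in H^2(X^{\rm an},\mu_n)=H^2_{\text{ét}}(X,\mu_n).$$
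The proof of Theorem A gives a weight-one bundle $E$ of rank $r>0$ on the algebraic gerbe of $\beta$. After taking a multiple, $n$ divides $r$, so $\det E$ descends to $X$. The bundle
$$E'=E\otimes\bigl((\det E)^{-1}\oplus\mathcal O^{r-1}\bigr)$$
has weight one, rank $m=r^2$, and trivial determinant. Its projectivization descends to $X$.

Fix a trivialization of $\det E'$. Pulling $E'$ back along local objects of the gerbe gives local $\mathrm{SL}_m$-liftings of this projective bundle. This defines a morphism of gerbes compatible with $\mu_n\subset\mu_m$. Hence the gerbe of liftings and $\beta$ have the same image in $H^3_{\mathcal D}(X,\mathbf Z(p))$. ∎

## References

[Ald] E. Aldrovandi, *2-Gerbes bound by complexes of gr-stacks, and cohomology*, J. Pure Appl. Algebra 212 (2008).

[Con] B. Conrad, *The Keel–Mori theorem via stacks*, manuscript, 2005.

[dJ] A. J. de Jong, *A result of Gabber*, manuscript.

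[EHKV] D. Edidin, B. Hassett, A. Kresch, A. Vistoli, *Brauer groups and quotient stacks*, Amer. J. Math. 123 (2001), 761–777.

[Gab] O. Gabber, *Some theorems on Azumaya algebras*, in Lecture Notes in Math. 844, Springer, 1981, 129–209.

[Gir] J. Giraud, *Cohomologie non abélienne*, Springer, 1971.

[Gro] A. Grothendieck, *Le groupe de Brauer I, II*, in Dix exposés sur la cohomologie des schémas, North-Holland, 1968.

[Grs] P. Gross, *Tensor generators on schemes and stacks*, Algebraic Geometry 4 (2017); arXiv:1306.5418.

[KM] S. Keel, S. Mori, *Quotients by groupoids*, Ann. of Math. 145 (1997), 193–213.

[KV] A. Kresch, A. Vistoli, *On coverings of Deligne–Mumford stacks and surjectivity of the Brauer map*, Bull. London Math. Soc. 36 (2004); numbering as in arXiv:math/0301249.

[Ma1] S. Mathur, *The resolution property via Azumaya algebras*, arXiv:1711.04871.

[Ma2] S. Mathur, *Experiments on the Brauer map in high codimension*, Algebra Number Theory 16 (2022); arXiv:2002.12205.

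[Par] J. Pardon, *Enough vector bundles on orbispaces*, Compositio Math. 158 (2022).

[Ry1] D. Rydh, *Existence and properties of geometric quotients*, J. Algebraic Geom. 22 (2013).

[Ry2] D. Rydh, *Noetherian approximation of algebraic spaces and stacks*, J. Algebra 422 (2015).

[Sch] S. Schröer, *There are enough Azumaya algebras on surfaces*, Math. Ann. 321 (2001).

[St] The Stacks Project Authors, *The Stacks Project*.

[Sur] *The intrinsic approach to moduli theory*, survey, arXiv:2603.21412 (2026).

[Tot] B. Totaro, *The resolution property for schemes and stacks*, J. Reine Angew. Math. 577 (2004); arXiv:math/0207210.

[TT] R. W. Thomason, T. Trobaugh, *Higher algebraic K-theory of schemes and of derived categories*, in The Grothendieck Festschrift III, Birkhäuser, 1990.
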